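\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Contact interactions for $N+M$ fermions]{Contact interactions for $N+M$ fermions of arbitrary masses: zero-range limit, Efimov effect, and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ fermions of one species and $M$ of another in three dimensions, with a zero-range interaction between the species. We prove that the mass ratios for which the Ter-Martirosyan--Skornyakov form is stable make up an interval, and that this interval governs the behaviour of ordinary Schr\"odinger operators. In its interior the contact Hamiltonian is, for every scattering length, a norm resolvent limit of Hamiltonians with rescaled local pair potentials. Outside it, no such family is uniformly bounded from below. If the system is unstable while its proper subsystems are strictly stable, resonant short-range potentials produce infinitely many bound states, and we determine the asymptotics of their number, with a universal coefficient. We also give a necessary and sufficient condition for the contact condition at unitarity to select a unique self-adjoint operator.
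\end{abstract}

\maketitle

\section{Introduction}

We study $N$ identical fermions of one species and $M$ identical fermions of a second species in $\R^3$. Particles of different species interact at zero range, through the Bethe--Peierls condition
\begin{equation}\label{eq:BP}
\psi\;\sim\;\xi\,\big(|r|^{-1}+\alpha\big)\qquad\text{as } r\to0 .
\end{equation}
Here $r$ is the relative position of the two particles and $-\alpha^{-1}$ is the scattering length. The case $\alpha=0$ is called unitarity.

Condition \eqref{eq:BP} is implemented by the Ter-Martirosyan--Skornyakov (TMS) quadratic form \cite{DFT,FT}. Depending on the mass ratio $m$, this form is either non-negative at unitarity, and then called stable, or unbounded from below for every $\alpha$, which is the Thomas effect. For the $2+1$ system the threshold is $m^*\approx(13.607)^{-1}$ \cite{CDFMT12}. The spectrum for $m>m^*$ was analysed by Becker, Michelangeli, and Ottolini \cite{BMO}, who point to the general $N+M$ system as an open problem. Moser and Seiringer proved stability of the $N+1$ system for all $N$ when $m\geqslant0.36$ \cite{MS1}, and of the $2+2$ system when $m_2<m<m_2^{-1}$, with $m_2\approx0.58$ \cite{MS2}.

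Stability alone leaves three basic questions unanswered.

The first is whether the model is the limit of Schr\"odinger operators with potentials of shrinking support. This is classical for two particles \cite{AGHH}, and there are norm resolvent results in dimensions one and two \cite{BCFT,GH}. For the three-dimensional $N+M$ model the question is stated as open in \cite{MS2}.

The second is the link between the Thomas effect and the Efimov effect, namely the accumulation of infinitely many bound states at zero energy for resonant short-range potentials. A rigorous treatment of this link is called for in \cite{CDFMT12}. The Efimov effect is well understood for three particles \cite{Ya,Ta,So}, and for the $2+1$ system it occurs when $m<m^*$ and not when $m>m^*$ \cite{BT}. Numerical work predicts four-body and five-body Efimov effects in the $3+1$ and $4+1$ systems \cite{CMP,BP}, and none in the $2+2$ system \cite{EC}. The absence theorems for four or more particles \cite{Gr,BBV} concern a different threshold situation, in which the resonance does not lie in the pairs.

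The third is whether \eqref{eq:BP} determines the Hamiltonian uniquely. For the $2+1$ system this is expected to change at a second threshold $m^{**}\approx(8.62)^{-1}$ \cite{CDFMT15,BMO}.

We answer these questions for arbitrary $N$ and $M$ in terms of one family of scale-invariant quantities, the optimal Hardy constants of the TMS forms of the system and of its subsystems. The stable mass ratios form an interval, and in its interior all these constants are strictly positive. There the contact Hamiltonian is the norm resolvent limit of short-range Hamiltonians, and at unitarity it is the only self-adjoint realisation of \eqref{eq:BP} exactly when all the constants are at least one. When the constant of the whole system is negative and the others are positive, the Efimov effect occurs, with a counting law of the type found by Sobolev \cite{So} for three particles.

We do not compute the stability intervals, for which we rely on the works quoted above, and our main results exclude their end points.

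The proofs use neither Faddeev--Yakubovsky equations nor estimates on the charge operator. Away from triple collisions we write the energy as a weighted Dirichlet form, in the spirit of \cite{AHS,FS}. This makes it affine in the inverse masses and makes the zero-range limit elementary. Triple and higher collisions are controlled by Hardy inequalities that are uniform in the range, proved by induction on the number of particles with the geometric localisation method \cite{CFKS}. The separation of the hyperradius is familiar in physics \cite{WC}, and Hardy inequalities are a known route to essential self-adjointness \cite{NN}.

Section \ref{sec:setting} contains the setting and the results. Sections \ref{sec:local}--\ref{sec:compact} develop the tools, and the remaining Sections prove the theorems.

\textbf{Notation.} We write $K$ and $\kappa$ for a large and a small positive constant. They may change from line to line and never depend on the range $\eps$. We set $\langle x\rangle=(1+|x|^2)^{1/2}$ and $x_+=\max\{x,0\}$. A quadratic form and its polarisation share the same symbol. A function is called symmetric, or antisymmetric, if it is so under permutations within each species.

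\section{Setting and main results}\label{sec:setting}

Let $N,M\geqslant1$ with $N+M\geqslant3$, and let $\cN$ be the set of all particles. The $N$ particles of type A have kinetic energy $-a\Delta$, and the $M$ particles of type B have kinetic energy $-(1-a)\Delta$, where $a\in(0,1)$. The mass of B divided by the mass of A is $m=a/(1-a)$.

For $C\subset\cN$ with $|C|\geqslant2$, let $X_C$ be the space of configurations of $C$ modulo translations. We give it the Euclidean structure in which the internal kinetic energy is $-\Delta$, and we denote its norm, the hyperradius, by $R_C$. The Hilbert space $\cH_C$ is the antisymmetric subspace of $L^2(X_C)$. All objects below are defined for every $C$, and we drop the subscript when it is clear.

A \emph{pair} $e$ consists of one particle of each type. Its relative position is $r_e$, and $\Gamma_e=\{r_e=0\}$. The distance to $\Gamma_e$ is $|r_e|$, and the variables $r_e$ of disjoint pairs are orthogonal. Two distinct pairs \emph{overlap} if they share a particle. The set $\Sigma$ of \emph{triple collisions} is the union of the $\Gamma_e\cap\Gamma_{e'}$ over overlapping pairs. A \emph{cluster} is any $C$ with $|C|\geqslant2$ that is not a pair.

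We define the contact form on the space
\[
\cC:=\Big\{u\prod_e|r_e|^{-1}\;\Big|\;u\in C_c^\infty(X\setminus\Sigma)\text{ antisymmetric}\Big\}.
\]
A positive function $G$ on an open subset of $X\setminus\Sigma$ is \emph{adapted} if, near each point, $G=g\prod_{e\in E}|r_e|^{-1}$. Here $E$ is the set of pairs with $r_e=0$ at that point, and $g$ is smooth and positive, with vanishing normal derivatives on $\Gamma_e$ for $e\in E$. For $\psi\in\cC$ and $G$ adapted near its support we set
\begin{equation}\label{eq:F}
\begin{gathered}
F(\psi):=\int G^2\,|\nabla(\psi/G)|^2-\int\frac{\Delta G}{G}\,|\psi|^2,\\
B(\psi):=\sum_e\lim_{\eta\downarrow0}\frac1\eta\int_{|r_e|<\eta}|\psi|^2,\qquad F_\alpha:=F+\alpha B .
\end{gathered}
\end{equation}
The Laplacian of $G$ is taken off the hyperplanes $\Gamma_e$. In Section \ref{sec:local} we check that $F$ does not depend on $G$ and that $F_\alpha$ describes the same model as the TMS form. In particular, for $N=2$ and $M=1$ it defines the operator studied in \cite{BMO}, up to the normalisation of $\alpha$.

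The \emph{stability set} and the \emph{Hardy constants} are
\[
I_{N,M}:=\{a\in(0,1)\,|\,F\geqslant0\},\qquad
\ell_C:=\inf_{0\ne\psi\in\cC_C}\frac{F_C(\psi)}{\|R_C^{-1}\psi\|^2}.
\]

\begin{theorem}[Critical masses]\label{thm:mass}~
\begin{itemize}
\item[(i)] $I_{N,M}$ is a relatively closed interval of $(0,1)$, possibly empty, and $I_{N,M}\subset I_{N',M'}$ whenever $N'\leqslant N$ and $M'\leqslant M$.
\item[(ii)] If $a$ is an interior point of $I_{N,M}$, then $\ell_C>0$ for every cluster $C\subset\cN$.
\item[(iii)] There are masses $m^*=m_2^*\leqslant m_3^*\leqslant\dots\leqslant0.36$ such that the $N+1$ system is stable if and only if $m\geqslant m_N^*$. For $m>m_N^*$ one has $F_\alpha\geqslant-\alpha^2(m+1)/(m-m_N^*)$.
\end{itemize}
\end{theorem}

Next we introduce the short-range Hamiltonians. Let $v$ be bounded, radial, and supported in the unit ball. We assume that it is \emph{resonant}: the equation $(-\Delta+v)\varphi=0$ has a positive solution with $\varphi(r)=|r|^{-1}$ for $|r|\geqslant1$. An example is $-\frac{\pi^2}{4}$ times the indicator of the unit ball. Let $w\geqslant0$ be bounded, radial, and compactly supported. On $\cH$ we define
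\begin{equation}\label{eq:S}
\begin{gathered}
S^\eps:=-\Delta+\eps^{-2}\sum_e v(r_e/\eps)+\eps^{-2}\sum_{\{i,j\}\text{ of equal type}}w\big((x_i-x_j)/\eps\big),\\
B_\eps:=\frac{4\pi}{\eps\int|v|\varphi^2}\sum_e|v(r_e/\eps)|,\qquad S^\eps_\alpha:=S^\eps+\alpha B_\eps,\qquad S:=S^1 .
\end{gathered}
\end{equation}
For $v\leqslant0$, the term $\alpha B_\eps$ is the usual detuning of the coupling constant. The operator $S^\eps$ is unitarily equivalent to $\eps^{-2}S$.

A bound cluster would have energy of order $-\eps^{-2}$, so it must be excluded. We say that $(v,w)$ is \emph{subcritical} on a cluster $C$ if $S_C\geqslant\kappa\langle R_C\rangle^{-2}$ for some $\kappa>0$. This holds automatically when $C$ contains only one species, by Hardy's inequality, and it is preserved when $w$ increases.

\begin{theorem}[Zero-range limit]\label{thm:limit}~
\begin{itemize}
\item[(i)] Let $a$ be an interior point of $I_{N,M}$. For every $\alpha\in\R$ the form $F_\alpha$ is closable and bounded from below. Let $H_\alpha$ be the associated self-adjoint operator. For every resonant $v$ there is a $w$ such that $(v,w)$ is subcritical on all clusters. For every such $(v,w)$,
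\[
S^\eps_\alpha\longrightarrow H_\alpha\quad\text{in the norm resolvent sense as }\eps\downarrow0 .
\]
\item[(ii)] Let $a\notin I_{N,M}$. Then $F_\alpha$ is unbounded from below for every $\alpha$. For all $v,w,\alpha$ one has $\inf\sigma(S^\eps_\alpha)\leqslant-\kappa\eps^{-2}$ when $\eps$ is small.
\end{itemize}
\end{theorem}

With the stability results quoted in the Introduction, part (i) applies to the $2+1$ system in the optimal range $m>m^*$, to the $N+1$ system for every $N$ and $m>0.36$, and to the $2+2$ system for $m_2<m<m_2^{-1}$. In particular, the trimer energies of \cite{BMO} are limits of eigenvalues of ordinary Schr\"odinger operators.

For the next result let $d=\dim X$, and write $\psi=R^{1-d/2}\Psi(t,\omega)$, where $t=\log R$ and $\omega\in\mathbb S^{d-1}$. We shall see that
\begin{equation}\label{eq:sep}
F(\psi)=\int_\R\big(\|\partial_t\Psi\|^2+\cL(\Psi)\big)\,\ud t,\qquad\|R^{-1}\psi\|^2=\int_\R\|\Psi\|^2\,\ud t .
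\end{equation}
The \emph{hyperangular form} $\cL$ lives on the sphere and depends only on $N$, $M$, and $a$.

\begin{theorem}[Efimov effect]\label{thm:efimov}
Suppose that $a$ is interior to the stability set of every proper subsystem. Then $\cL$ is closable and bounded from below, with discrete spectrum $\ell_\cN=\ell_1\leqslant\ell_2\leqslant\cdots$. For every resonant $v$ there is a $w$ such that $(v,w)$ is subcritical on all proper clusters. For every such $(v,w)$ one has $\sigma_{\rm ess}(S)=[0,\infty)$, and the number $\mathsf n(E)$ of eigenvalues of $S$ not exceeding $E<0$ satisfies
\begin{equation}\label{eq:law}
\lim_{E\uparrow0}\frac{\mathsf n(E)}{\big|\log|E|\big|}=\frac1{2\pi}\sum_k\sqrt{(-\ell_k)_+}\;.
\end{equation}
This limit is positive if and only if $a\notin I_{N,M}$. If $a$ is interior to $I_{N,M}$, then $S$ has finitely many negative eigenvalues.
\end{theorem}

Applying the theorem to a minimal unstable cluster gives the equivalence of the two effects. Apart from finitely many mass ratios, the $N+M$ system has the Thomas effect exactly when it, or one of its subsystems, has the Efimov effect. The theorem covers the $3+1$ system for all $m>m^*$ and the $2+2$ system for all $m^*<m<1/m^*$.

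For $M=1$ and $N\geqslant3$, it places the genuine $(N+1)$-body Efimov effect in the window $m_{N-1}^*<m<m_N^*$. The numerical values are $1/m_3^*\approx13.384$ \cite{CMP} and $1/m_4^*\approx13.279$ \cite{BP}. We neither use nor prove them.

Finally, let $\cD$ consist of those $\psi\in\cC$ for which $\psi/G$ has vanishing normal derivatives on every $\Gamma_e$. This is condition \eqref{eq:BP} with $\alpha=0$. Let $\dot H$ be the operator with domain $\cD$ that acts as $-\Delta$ off the hyperplanes.

\begin{theorem}[Uniqueness]\label{thm:unique}
Let $a$ be an interior point of $I_{N,M}$. Then $H_{\alpha=0}$ is the Friedrichs extension of $\dot H$. The operator $\dot H$ is essentially self-adjoint if and only if $\ell_C\geqslant1$ for every cluster $C\subset\cN$.
\end{theorem}

For the $2+1$ system the hyperangular eigenvalues are known explicitly, and the lowest one crosses the value $1$ at $m^{**}$ \cite{KM,CDFMT15}. Theorem \ref{thm:unique} therefore gives the expected threshold at unitarity. When there are several extensions, Theorem \ref{thm:limit} shows that subcritical potentials always select the Friedrichs extension.

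\section{The energy away from triple collisions}\label{sec:local}

We first check that \eqref{eq:F} does not depend on $G$. Two adapted functions are related by $G'=gG$, where $g$ is smooth with vanishing normal derivatives. Hence
\[
\frac{\Delta G'}{G'}-\frac{\Delta G}{G}=\frac{\operatorname{div}(G^2\nabla g)}{gG^2}
\]
is locally bounded. One integration by parts shows that the two expressions for $F$ agree. The boundary terms on $\{|r_e|=\eta\}$ are $O(\eta)$.

Fix a smooth positive radial function $f$ on $\R^3\setminus\{0\}$ that equals $|r|^{-1}$ for $|r|\leqslant1$ and is constant for $|r|\geqslant2$. Set
\[
f_\delta(r):=\delta^{-1}f(r/\delta),\qquad G_\delta:=\prod_ef_\delta(r_e),\qquad U_\delta:=-\sum_e\frac{\Delta f_\delta}{f_\delta}(r_e).
\]
The function $U_\delta$ is bounded. Let $\Omega_\delta$ be the open set on which no two overlapping pairs both satisfy $|r_e|\leqslant2\delta$. Every compact subset of $X\setminus\Sigma$ lies in some $\Omega_\delta$.

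On $\Omega_\delta$, distinct factors of $G_\delta$ have orthogonal gradients. Indeed, either the two pairs are disjoint or one of the two factors is locally constant. Thus $G_\delta$ is adapted, and for $\psi\in\cC$ supported in $\Omega_\delta$,
\begin{equation}\label{eq:locF}
F(\psi)=\int G_\delta^2\,|\nabla(\psi/G_\delta)|^2+\int U_\delta|\psi|^2 .
\end{equation}
We normalise the Lebesgue measure on $X$ independently of $a$. Then $a$ enters \eqref{eq:locF} only through $|\nabla\cdot|^2=a\sum_{\rm A}|\nabla_i\cdot|^2+(1-a)\sum_{\rm B}|\nabla_i\cdot|^2$. Therefore \emph{$F$ is an affine function of $a$}, on a space $\cC$ that does not depend on $a$.

Let $Q_\eps$ be the form of $S^\eps$, and let $W_\eps\geqslant0$ be its part involving $w$. Put
\[
\varphi_\eps(r):=\eps^{-1}\varphi(r/\eps),\qquad J_\eps:=\prod_e|r_e|\varphi_\eps(r_e),\qquad G_{\delta,\eps}:=J_\eps G_\delta .
\]
The function $\varphi_\eps$ is comparable to $(|r|+\eps)^{-1}$. For $\eps<\delta$ we have $\kappa\leqslant G_{\delta,\eps}\leqslant KG_\delta$, with constants depending on $\delta$, and $G_{\delta,\eps}=G_\delta$ where all $|r_e|\geqslant\eps$. The same orthogonality gives, for $\psi\in H^1$ with compact support in $\Omega_\delta$,
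\begin{equation}\label{eq:locQ}
Q_\eps(\psi)=\int G_{\delta,\eps}^2\,|\nabla(\psi/G_{\delta,\eps})|^2+\int U_\delta|\psi|^2+W_\eps(\psi).
\end{equation}

\begin{lemma}\label{lem:recovery}
For $\chi\in\cC$ let $\chi^\eps:=J_\eps\chi$. As $\eps\downarrow0$,
\[
\chi^\eps\to\chi\ \text{ in }L^2,\quad W_\eps(\chi^\eps)\to0,\quad Q_\eps(\chi^\eps)\to F(\chi),\quad B_\eps(\chi^\eps)\to B(\chi).
\]
\end{lemma}

\begin{proof}
Locally $|\chi^\eps|^2\leqslant K\prod_{e\in E}|r_e|^{-2}$, where $E$ is a set of disjoint pairs. For $i,j$ of equal type, the variables $x_i-x_j$ and $r_e$, $e\in E$, are linearly independent. Hence $W_\eps(\chi^\eps)=O(\eps)$.

The smooth function $\chi^\eps/G_{\delta,\eps}=\chi/G_\delta$ does not depend on $\eps$, so the other limits follow by dominated convergence. For the last one we use $\eps^{-1}\int|v(r/\eps)|\varphi_\eps^2=\int|v|\varphi^2$ and $B(\chi)=4\pi\sum_e\|\xi_e\|^2$, where $\xi_e$ is the restriction of $|r_e|\chi$ to $\Gamma_e$.
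\end{proof}

Both $Q=Q_\eps$ and $Q=F$ obey the localisation formula
\begin{equation}\label{eq:IMS}
Q(\psi)=\sum_jQ(\theta_j\psi)-\sum_j\big\||\nabla\theta_j|\psi\big\|^2\qquad\text{if }\sum_j\theta_j^2=1 .
\end{equation}

Let us now compare with the TMS form \cite{FT,CDFMT12,MS2}. Fix $\lambda>0$. For charges $\xi_e\in H^{1/2}(\Gamma_e)$ with the appropriate symmetry, let
\[
u_\xi^\lambda:=4\pi(-\Delta+\lambda)^{-1}\sum_e\xi_e\delta_{\Gamma_e}.
\]
The charge operator $T_\lambda$ is defined on smooth charges by $u_\xi^\lambda=\xi_e|r_e|^{-1}-(T_\lambda\xi)_e+o(1)$ at generic points of $\Gamma_e$. Up to normalisations, the TMS form of $\psi=\phi+u_\xi^\lambda$, with $\phi\in H^1$, is
\begin{equation}\label{eq:TMS}
\|\nabla\phi\|^2+\lambda\|\phi\|^2-\lambda\|\psi\|^2+4\pi\sum_e\big\langle\xi_e,(T_\lambda\xi)_e+\alpha\xi_e\big\rangle .
\end{equation}
It is continuous in $(\phi,\xi)\in H^1\times H^{1/2}$ \cite{FT}.

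Let $\cC_0\subset\cD$ consist of the $\chi\in\cC$ that vanish near all intersections $\Gamma_e\cap\Gamma_{e'}$ and for which $|r_e|\chi$ is constant in the normal directions near $\Gamma_e$.

\begin{lemma}\label{lem:TMS}
The space $\cC_0$ is dense in $\cC$ for the weighted Sobolev norm in \eqref{eq:locF}, and it is dense in the domain of \eqref{eq:TMS}. On $\cC_0$ the form \eqref{eq:TMS} equals $F_\alpha$.
\end{lemma}

\begin{proof}
For disjoint $e,e'$, the measure $|r_e|^{-2}|r_{e'}|^{-2}\ud r_e\,\ud r_{e'}$ is two-dimensional Lebesgue measure in the variables $(|r_e|,|r_{e'}|)$. A logarithmic cut-off therefore removes a neighbourhood of $\Gamma_e\cap\Gamma_{e'}$ at arbitrarily small cost. Next, replace $|r_e|\chi$ on $\{|r_e|<\eta\}$ by its value at the projection onto $\Gamma_e$, and interpolate on $\{\eta<|r_e|<2\eta\}$. This changes the gradient by a bounded amount on a set of weighted measure $O(\eta)$. The first claim follows.

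For $\chi\in\cC_0$, let $h\in L^2$ be $-\Delta\chi$ computed off the hyperplanes. As distributions, $-\Delta\chi=h+4\pi\sum_e\xi_e\delta_{\Gamma_e}$. Hence $\chi=\phi+u_\xi^\lambda$ with $\phi=(-\Delta+\lambda)^{-1}(h+\lambda\chi)\in H^2$. Since $\chi$ has no constant term at $\Gamma_e$, the trace of $\phi$ there is $(T_\lambda\xi)_e$. Expanding $\langle\phi+u_\xi^\lambda,(-\Delta+\lambda)\phi\rangle$ shows that \eqref{eq:TMS} equals $\langle\chi,h\rangle+\alpha B(\chi)=F_\alpha(\chi)$.

Finally, subspaces of codimension three have zero $H^1$-capacity. So the charges of elements of $\cC_0$ are dense in $H^{1/2}$, and the elements of $\cC_0$ with zero charge are dense in $H^1\cap\cH$. This proves the second claim.
\end{proof}

Thus $F\geqslant0$ if and only if the TMS form is non-negative at unitarity. When $F_\alpha$ is semi-bounded and closable, its closure is the closure of the TMS form.

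\section{Hardy inequalities uniform in the range}\label{sec:hardy}

We use the standard cluster partition of unity \cite[Chapter 3]{CFKS}, namely $\theta_0^2+\sum_D\theta_D^2=1$ on $X_C$, where $D=\{C_1,C_2\}$ runs over the splittings of $C$ into two non-empty parts. The function $\theta_0$ is radial with compact support, and all gradients are $O(\langle R\rangle^{-1})$. The function $\theta_D$ is invariant under the permutations of identical particles within each part. On its support, the distance between the two parts exceeds both $\kappa\langle R\rangle$ and the range of the potentials.

On the support of $\theta_D$, the operator $S_C$ therefore coincides with
\[
S_D:=S_{C_1}+S_{C_2}-\Delta\quad\text{on}\quad\cH_D:=\cH_{C_1}\otimes\cH_{C_2}\otimes L^2(\R^3),
\]
and $\theta_D$ maps $\cH_C$ into $\cH_D$. Parts with one particle contribute trivial factors. Set
\[
Z_C:=\sum_{\text{clusters }C'\subset C}\langle R_{C'}\rangle^{-2},\qquad V_C:=\sum_{e\subset C}|v(r_e)| .
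\]

\begin{proposition}\label{prop:hardy}
Let $(v,w)$ be subcritical on every cluster properly contained in $C$.
\begin{itemize}
\item[(i)] $S_C\geqslant\kappa Z_C-K\langle R_C\rangle^{-2}$.
\item[(ii)] If $C$ is a pair, or if $(v,w)$ is subcritical on $C$ too, then $S_C\geqslant\kappa Z_C$, and $V_C\leqslant K(LS_C+L^{-1})$ for all $L\geqslant1$.
\end{itemize}
\end{proposition}

\begin{proof}
For a pair we have $Z_C=0$ and $\langle\psi,S_C\psi\rangle=\int\varphi^2|\nabla u|^2\geqslant0$, where $u=\psi/\varphi$. On $|r|\geqslant1$ the measure $\varphi^2\ud r$ is $\ud|r|\,\ud\omega$. The one-dimensional trace inequality on $[1,1+L]$ bounds the integral of $|u|^2$ over the unit sphere by $K(L\langle\psi,S_C\psi\rangle+L^{-1}\|\psi\|^2)$. Poincar\'e's inequality in the unit ball then gives (ii).

We continue by induction on $|C|$. By (ii) for the two parts, $S_D\geqslant\kappa(Z_{C_1}+Z_{C_2})$. A cluster $C'$ meeting both parts has $R_{C'}\geqslant\kappa\langle R_C\rangle$ on the support of $\theta_D$. On the support of $\theta_0$ all potentials are bounded by $K\langle R_C\rangle^{-2}$. Now (i) follows from \eqref{eq:IMS}.

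If also $S_C\geqslant\kappa\langle R_C\rangle^{-2}$, a convex combination with (i) gives $S_C\geqslant\kappa Z_C$. On the support of $\theta_D$ we have $V_C=V_{C_1}+V_{C_2}$, so by induction
\[
\langle\psi,V_C\psi\rangle\leqslant K\sum_D\big(L\,Q_1(\theta_D\psi)+L^{-1}\|\theta_D\psi\|^2\big)+K\|\theta_0\psi\|^2 .
\]
By \eqref{eq:IMS} and $Q_1(\theta_0\psi)\geqslant0$, both $\sum_DQ_1(\theta_D\psi)$ and $\|\theta_0\psi\|^2$ are at most $Q_1(\psi)+K\|\langle R_C\rangle^{-1}\psi\|^2\leqslant KQ_1(\psi)$.
\end{proof}

Let $\varrho:=(\sum_TR_T^{-2})^{-1/2}$, where $T$ runs over the three-particle clusters containing both species. This function is symmetric, smooth off $\Sigma$, and comparable to the distance from $\Sigma$. It satisfies $|\nabla\varrho|\leqslant1$. By scaling, (i) yields
\begin{equation}\label{eq:H1}
Q_\eps\geqslant\kappa(\varrho^2+\eps^2)^{-1}-KR^{-2}.
\end{equation}
In case (ii) the last term is absent, and in addition
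\begin{equation}\label{eq:H2}
B_\eps\leqslant K(\eta\,Q_\eps+\eta^{-1})\qquad\text{for all }\eta\geqslant\eps .
\end{equation}
By Lemma \ref{lem:recovery}, all these inequalities pass to the limit $\eps=0$ on $\cC$. In particular, in case (i),
\begin{equation}\label{eq:H3}
F\geqslant\kappa R_{C'}^{-2}-KR^{-2}\qquad\text{for every cluster }C'\subset C .
\end{equation}

\section{Compactness}\label{sec:compact}

In this Section $O$ is either an open shell $\{R_1<R<R_2\}$ with $R_1>0$, or an open ball centred at the origin. For a shell we assume that $(v,w)$ is subcritical on all proper clusters. For a ball we assume that it is subcritical on all clusters. In both cases
\begin{equation}\label{eq:HO}
Q_\eps\geqslant\kappa(\varrho^2+\eps^2)^{-1}-K\qquad\text{on functions supported in }O .
\end{equation}
Hence $F\geqslant-K$ on the space $\cC(O)$ of functions in $\cC$ supported in $O$.

\begin{lemma}\label{lem:closable}
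$F$ is closable on $\cC(O)$. If $(v,w)$ is subcritical on all clusters, $F$ is closable on $\cC$.
\end{lemma}

\begin{proof}
Let $\chi_k\to0$ in $L^2$ be Cauchy for $F$, and fix a test function $\chi$. Choose smooth symmetric functions with $\theta^2+\tilde\theta^2=1$, such that $\theta=1$ near the support of $\chi$ and $\theta$ has compact support in some $\Omega_\delta$. By \eqref{eq:IMS} and the lower bound on $F$, the sequence $F(\theta\chi_k)$ is bounded. By \eqref{eq:locF}, $G_\delta\nabla(\theta\chi_k/G_\delta)$ is bounded in $L^2$, so it tends weakly to zero. Hence $F(\chi_k,\chi)\to0$. It follows that $F(\chi_k)=F(\chi_k,\chi_k-\chi_l)+F(\chi_k,\chi_l)\to0$, on taking $l$ large and then $k\to\infty$.
\end{proof}

We keep the symbol $F$ for the closure, and write $\cD[O]$ for its domain. The same argument shows that $F(\psi,\chi)$ is given by the polarised formula \eqref{eq:locF} when $\psi\in\cD[O]$ and $\chi\in\cC(O)$.

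\begin{lemma}\label{lem:compact}
Let $\eps_n\to0$. Let $\psi_n\in H^1\cap\cH$ be supported in a fixed compact subset of $O$, with $Q_{\eps_n}(\psi_n)$ and $\|\psi_n\|$ bounded. Then a subsequence converges in $L^2$ to some $\psi\in\cD[O]$. Along this subsequence,
\[
F(\psi)\leqslant\liminf_nQ_{\eps_n}(\psi_n),\qquad Q_{\eps_n}(\psi_n,\chi^{\eps_n})\to F(\psi,\chi)\quad\text{for all }\chi\in\cC(O).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: removal of the triple collisions.} If $\Sigma$ is empty, take $\theta=1$. Otherwise, for small $\eta$ choose functions $\theta,\tilde\theta$ of $\log\varrho$ with $\theta^2+\tilde\theta^2=1$, such that $\theta=0$ for $\varrho\leqslant\eta^2$, $\theta=1$ for $\varrho\geqslant\eta$, and both gradients are at most $K(\varrho|\log\eta|)^{-1}$. By \eqref{eq:HO}, $\int(\varrho^2+\eps_n^2)^{-1}|\psi_n|^2\leqslant K$. For $\eps_n\leqslant\eta^2$, this bound, \eqref{eq:IMS}, and $Q_{\eps_n}(\tilde\theta\psi_n)\geqslant-K\|\tilde\theta\psi_n\|^2$ give
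\begin{equation}\label{eq:cut}
\|\tilde\theta\psi_n\|\leqslant K\eta,\qquad Q_{\eps_n}(\theta\psi_n)\leqslant Q_{\eps_n}(\psi_n)+K|\log\eta|^{-2},
\end{equation}
with $K$ independent of $\eta$.

\emph{Step 2: the limit for fixed $\eta$.} The functions $\theta\psi_n$ are supported in a fixed compact subset of some $\Omega_\delta$. Put $u_n:=\theta\psi_n/G_{\delta,\eps_n}$. By \eqref{eq:locQ}, both $\|G_{\delta,\eps_n}\nabla u_n\|$ and $W_{\eps_n}(\theta\psi_n)$ are bounded. Since $G_{\delta,\eps_n}\geqslant\kappa$, a subsequence of $u_n$ converges to some $u$, weakly in $H^1$ and strongly in $L^2$. Testing away from the hyperplanes shows that $G_{\delta,\eps_n}\nabla u_n\rightharpoonup G_\delta\nabla u$ in $L^2$.

No mass concentrates on the hyperplanes. Indeed, in $\R^3$ one has $\operatorname{div}\big(r(|r|+\eps)^{-5/2}\big)\geqslant\frac12(|r|+\eps)^{-5/2}$. A cut-off and an integration by parts give
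\[
\int_{|r|<\delta}\frac{|g|^2}{(|r|+\eps)^{5/2}}\leqslant K_\delta\int_{|r|<\delta}\frac{|\nabla g|^2+|g|^2}{(|r|+\eps)^2}.
\]
Apply this to $u_n$ in the directions normal to $\Gamma_e$. On its support, the other factors of $G_{\delta,\eps_n}$ are constant in these directions. We obtain $\int_{|r_e|<s}|\theta\psi_n|^2\leqslant K_\delta(s+\eps_n)^{1/2}$ for $s<\delta$. Hence $\theta\psi_n\to G_\delta u$ in $L^2$, and by \eqref{eq:locQ}
\[
\int G_\delta^2|\nabla u|^2+\int U_\delta G_\delta^2|u|^2\leqslant\liminf_nQ_{\eps_n}(\theta\psi_n).
\]

Locally on $\Omega_\delta$, the weight $G_\delta^2$ is comparable to a product of factors $|r_e|^{-2}$ in orthogonal three-dimensional variables. It is therefore locally a Muckenhoupt $A_2$ weight, and radial mollifications of $u$ converge to $u$ in the weighted Sobolev norm \cite[Section 2.1]{Tu}. They are antisymmetric. Thus $G_\delta u\in\cD[O]$, and the left side of the last inequality is $F(G_\delta u)$.

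\emph{Step 3: conclusion.} Let $\eta\to0$ along a sequence, and take a diagonal subsequence in $n$. By \eqref{eq:cut}, $\psi_n$ converges in $L^2$ to some $\psi$. Moreover $\theta\psi\to\psi$, and $F(\theta\psi)\leqslant\liminf_n Q_{\eps_n}(\psi_n)+K|\log\eta|^{-2}$. A closed form is lower semicontinuous, which gives $\psi\in\cD[O]$ and the asserted inequality.

Given $\chi$, choose $\eta$ so that $\theta=1$ near its support. In the polarised formula \eqref{eq:locQ} for $Q_{\eps_n}(\theta\psi_n,\chi^{\eps_n})$, the first two terms converge by Step 2. The third tends to zero by the Cauchy--Schwarz inequality and Lemma \ref{lem:recovery}.
\end{proof}

\section{Counting the bound states}\label{sec:count}

The function $G=\prod_ef_\delta(r_e/R)$ is homogeneous of degree zero. It is adapted on the cone where no two overlapping pairs both satisfy $|r_e|\leqslant2\delta R$. Using it in \eqref{eq:F} and passing to polar coordinates gives \eqref{eq:sep}, with
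\[
\cL(\Phi)=\int_{\mathbb S^{d-1}}G^2|\nabla_\omega(\Phi/G)|^2+\int_{\mathbb S^{d-1}}\Big(\frac{(d-2)^2}{4}-\frac{\Delta_\omega G}{G}\Big)|\Phi|^2 .
\]
This form is defined on the restrictions $\Phi$ of functions of $\cC$ to the sphere. For such $\Phi$ and $g\in C_c^\infty(\R)$, the function $R^{1-d/2}g(t)\Phi(\omega)$ belongs to $\cC$.

\begin{proposition}\label{prop:count}
Let $C$ be a cluster, and let $(v,w)$ be subcritical on all its proper clusters. Then $\cL$ is closable and bounded from below, with discrete spectrum and $\ell_1=\ell_C$. Moreover $\sigma_{\rm ess}(S)=[0,\infty)$, and \eqref{eq:law} holds. If $\ell_C>0$, then $S$ has finitely many negative eigenvalues, and $w$ can be increased so that $(v,w)$ is subcritical on $C$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:closable}, $F$ is semi-bounded and closable on every shell. Applying Lemma \ref{lem:compact} to the approximations of Lemma \ref{lem:recovery} shows that its form domain embeds compactly in $L^2$. With a fixed $g$ in \eqref{eq:sep}, these properties transfer to $\cL$. Taking $g$ slowly varying gives $\ell_1=\ell_C$. On a shell of logarithmic length $\tau$, the Dirichlet operator $-\partial_t^2+\cL$ has the eigenvalues
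\begin{equation}\label{eq:modes}
\ell_k+(\pi j/\tau)^2,\qquad k,j\geqslant1 .
\end{equation}

By Proposition \ref{prop:hardy}(i), $S\geqslant-K\langle R\rangle^{-2}$. The right side is a relatively compact perturbation, so $\sigma_{\rm ess}(S)\subset[0,\infty)$. Weyl sequences with all particles far apart give the reverse inclusion.

\emph{Lower bound.} Let $\Lambda:=\sum_k\sqrt{(-\ell_k)_+}$, and fix $\tau$. By \eqref{eq:modes} there is a subspace of $\cC(\{1<R<e^\tau\})$ on which $F$ is negative definite, of dimension at least $\tau\Lambda/\pi-k_0$. Here $k_0$ is the number of negative $\ell_k$. By Lemma \ref{lem:recovery}, $Q_\eps\leqslant-\kappa$ on its image under $J_\eps$ for all small $\eps$.

After rescaling, each shell $\{L<R<Le^\tau\}$ with $L\geqslant L_0$ supports a subspace of that dimension on which $S\leqslant-\kappa L^{-2}$. There are $\frac1{2\tau}|\log|E||-O(1)$ disjoint shells of this kind with $\kappa L^{-2}\geqslant|E|$. The min-max principle and the limit $\tau\to\infty$ give $\liminf\mathsf n(E)/|\log|E||\geqslant\Lambda/2\pi$.

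\emph{Upper bound on one shell.} Fix $\eta,\tau>0$. We claim that for all large $L$, any subspace of functions supported in $\{L\leqslant R\leqslant Le^\tau\}$ on which $S\leqslant\eta R^{-2}$ has dimension at most
\begin{equation}\label{eq:nu}
\nu(\eta,\tau):=\frac{\tau+2}{\pi}\sum_k\sqrt{(\eta-\ell_k)_+}\;.
\end{equation}
Suppose not. Rescaling with $\eps_n=L_n^{-1}\to0$ gives subspaces of a fixed dimension larger than $\nu$, supported in $\{1\leqslant R\leqslant e^\tau\}$, on which $Q_{\eps_n}\leqslant\eta R^{-2}$. Apply Lemma \ref{lem:compact}, with $O=\{e^{-1}<R<e^{\tau+1}\}$, to orthonormal bases and then to their linear combinations. The limit is a subspace of $\cD[O]$ of the same dimension on which $F\leqslant\eta R^{-2}$. This contradicts \eqref{eq:sep} and \eqref{eq:modes}.

\emph{Upper bound.} Fix $\eta>0$, and take $\tau$ and then $t_0$ large. Choose a partition $\theta_{\rm in}^2+\sum_{j\geqslant0}\theta_j^2=1$ in the variable $t$, where $\theta_{\rm in}$ is supported in $t\leqslant t_0$ and $\theta_j$ in $[t_0+j\tau-\sqrt\tau,\,t_0+(j+1)\tau]$. We can arrange that the squared derivatives sum to at most $K/\tau\leqslant\eta$. Then \eqref{eq:IMS} gives
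\begin{equation}\label{eq:windows}
S\geqslant\theta_{\rm in}(S-K)\theta_{\rm in}+\sum_{j\geqslant0}\theta_j(S-\eta R^{-2})\theta_j .
\end{equation}
The inner ball contributes a number of eigenvalues that is bounded independently of $E$. Shells on which $R^2>K/|E|$ contribute nothing, because $S\geqslant-KR^{-2}$. Each of the remaining $\frac1{2\tau}|\log|E||+O(1)$ shells contributes at most $\nu(\eta,\tau+\sqrt\tau)$. Letting $E\uparrow0$, then $\tau\to\infty$, then $\eta\downarrow0$ proves \eqref{eq:law}.

If $\ell_1>0$, take $2\eta<\ell_1$. Then $\nu(2\eta,\cdot)=0$, so $S\geqslant2\eta R^{-2}$ on each shell in \eqref{eq:windows}. Only the inner ball contributes to $\mathsf n(E)$, which is therefore bounded. Moreover
\[
S\geqslant\kappa\langle R\rangle^{-2}-K\,\mathbf 1_{\{R\leqslant e^{t_0}\}} .
\]
A cluster contains two particles of equal type, and their distance is bounded on the ball $\{R\leqslant e^{t_0}\}$. Adding to $w$ a large multiple of the indicator of a large ball removes the negative term.
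\end{proof}

\section{Dependence on the masses}\label{sec:mass}

In this Section we prove Theorems \ref{thm:mass} and \ref{thm:efimov}. We write $F^a$ to display the parameter. Formula \eqref{eq:locF} defines $F^a$ also for $a=1$, where the particles of type B do not move.

\begin{proof}[Proof of Theorem \ref{thm:mass}(i) and (iii)]
Since $F^a$ is affine in $a$, the set $I_{N,M}$ is convex and relatively closed.

Suppose that $F_C(\chi)<0$ for some $\chi\in\cC_C$ with $C\subsetneq\cN$. Write $X=X_C\oplus X_C^\perp$. Take $\zeta\in C_c^\infty(X_C^\perp)$ with $\|\nabla\zeta\|/\|\zeta\|$ small, supported where the centre of mass of $C$ and the remaining particles lie in far separated regions. The permuted copies of $\chi\otimes\zeta$ either agree up to sign or have disjoint supports. Their antisymmetric sum belongs to $\cC$, and its energy is a positive multiple of $F_C(\chi)\|\zeta\|^2+\|\chi\|^2\|\nabla\zeta\|^2<0$. This proves (i).

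For $M=1$, the form $F^1+\alpha B$ is that of $N$ independent fermions with a fixed point interaction. The one-body operator is non-negative for $\alpha\geqslant0$, and for $\alpha<0$ its only negative spectrum is the simple eigenvalue $-\alpha^2$ \cite[Chapter I.1]{AGHH}. Hence $F^1\geqslant0$, and $F^1+\alpha B\geqslant-\alpha^2$ by the exclusion principle.

It follows that the stable masses form a half-line $[m_N^*,\infty)$. The thresholds are non-decreasing by (i). By Lemma \ref{lem:TMS}, the value $m_2^*=m^*$ follows from \cite[Theorems 2.1 and 2.2]{CDFMT12}. The bound $0.36$ follows from \cite[Theorem 1]{MS1} and the numerical evaluation given there.

For $m>m_N^*$ let $a_N$ correspond to $m_N^*$, and set $q:=(m-m_N^*)/(m+1)$. Then $F^a=(1-q)F^{a_N}+qF^1$, so $F_\alpha\geqslant q(F^1+q^{-1}\alpha B)\geqslant-\alpha^2/q$.
\end{proof}

The next lemma turns non-negativity on an interval of masses into strict positivity.

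\begin{lemma}\label{lem:strict}
Let $C$ be a cluster with $F_C^{a'}\geqslant0$ for all $a'$ near $a$. Suppose that, at the parameter $a$, some $(v,w)$ is subcritical on all proper clusters of $C$. Then $\ell_C>0$ at $a$.
\end{lemma}

\begin{proof}
If $C$ contains one species only, this is Hardy's inequality. Otherwise, exchanging the species if necessary, we may assume that $C$ contains at least two particles of type B. Let $y=(y_j)$ denote their configuration modulo translations, and $R_{\rm B}$ its hyperradius. Let $x$ denote the positions of the A particles relative to the centre of mass of the B particles.

Suppose that $\ell_C=0$. By Proposition \ref{prop:count}, $\cL$ has a normalised eigenfunction $\Phi$ with eigenvalue zero. Put $\psi:=R^{1-d/2}\Phi$. By \eqref{eq:H3}, $R_{\rm B}^{-1}\Phi\in L^2(\mathbb S^{d-1})$. Polar coordinates give
\[
\int_{1\leqslant R_{\rm B}\leqslant2}|\psi|^2=\frac32\int_{\mathbb S^{d-1}}R_{\rm B}^{-2}|\Phi|^2<\infty .
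\]
By homogeneity, $\psi(\cdot,y)$ is square integrable for almost every $y$.

Let $g\in C_c^\infty(\R)$ equal $1$ near $0$, and set $\psi_k:=g(t/k)\psi$. By \eqref{eq:sep}, $F^a(\psi_k)=O(1/k)$. For $a'$ near $a$ we have $F^{a'}+F^{2a-a'}=2F^a$, and hence $0\leqslant F^{a'}\leqslant2F^a$. Since $F^1$ is a linear combination of $F^a$ and $F^{a'}$,
\begin{equation}\label{eq:relbound}
|F^1(\zeta,\chi)|\leqslant K\,F^a(\zeta)^{1/2}F^a(\chi)^{1/2}\qquad\text{for }\zeta,\chi\in\cC .
\end{equation}

Let $h_y$ be the one-body operator with point interactions at the points $y_j$, all with $\alpha=0$. Let $\mathcal K_y$ be the sum of its copies on the antisymmetric space of the A particles. Take a smooth function $\gamma$ on $\R^3\setminus\{0\}$ of small support that equals $|r|^{-1}$ near $0$. The functions
\[
\phi+\sum_jq_j\gamma(\cdot-y_j),\qquad\phi\in C_c^\infty(\R^3\setminus\{y_j\}_j),\quad q_j\in\mathbb C,
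\]
form an operator core of $h_y$. So their Slater determinants span an operator core of $\mathcal K_y$. Such a determinant vanishes when two A particles are close to the same $y_j$.

Keep the $\phi$'s and $q_j$'s fixed, multiply the determinant by a smooth function of $y$ supported near a configuration of distinct points, and antisymmetrise in the B particles. The result is a function $\chi\in\cC$ with $F^1(\zeta,\chi)=\langle\zeta,\mathcal K_y\chi\rangle$ for all $\zeta\in\cC$. Approximating $\psi_k$ by such $\zeta$, we obtain $|\langle\psi_k,\mathcal K_y\chi\rangle|\leqslant Kk^{-1/2}$ from \eqref{eq:relbound}. For large $k$ we have $\psi_k=\psi$ on the support of $\chi$, so $\langle\psi,\mathcal K_y\chi\rangle=0$. Using a countable dense family of determinants, we conclude that $\psi(\cdot,y)\in\ker\mathcal K_y$ for almost every $y$.

The spectrum of $h_y$ consists of an absolutely continuous part and finitely many non-positive eigenvalues \cite[Chapter II.1]{AGHH}. An eigenfunction with eigenvalue zero must have the form $\sum_jq_j|x-y_j|^{-1}$, with
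\[
\sum_{k\ne j}q_k|y_j-y_k|^{-1}=0\qquad\text{for all }j .
\]
The determinant of this system is real analytic in $y$. It does not vanish identically, as one sees by arranging the points in far separated groups of two or three. So for almost every $y$ all eigenvalues of $h_y$ are negative, and then so are all eigenvalues of $\mathcal K_y$. Hence $\psi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:mass}(ii) and \ref{thm:efimov}]
Fix a resonant $v$. Let $C$ be a cluster whose stability set has $a$ as an interior point. By Theorem \ref{thm:mass}(i), the same is true of its subclusters.

We show by induction on $|C|$ that $\ell_C>0$, and that some $(v,w)$ is subcritical on $C$ and on all its subclusters. Adding the finitely many potentials $w$ supplied by the induction hypothesis gives subcriticality on all proper clusters. Lemma \ref{lem:strict} then gives $\ell_C>0$, and Proposition \ref{prop:count} provides the enlarged $w$. This proves Theorem \ref{thm:mass}(ii) and the existence of $w$ in Theorems \ref{thm:limit} and \ref{thm:efimov}.

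The rest of Theorem \ref{thm:efimov} is Proposition \ref{prop:count}, since $\ell_1<0$ if and only if $a\notin I_{N,M}$.
\end{proof}

\section{Norm resolvent convergence}\label{sec:norm}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
For (ii), take $\chi\in\cC$ with $F(\chi)<0$. When a normalised function is contracted by a factor $s$, $F$ is multiplied by $s^2$ and $B$ by $s$. So $F_\alpha$ is unbounded from below. By Lemma \ref{lem:recovery} and scaling, $\inf\sigma(S)<0$. The claim follows because $\inf\sigma(S^\eps)=\eps^{-2}\inf\sigma(S)$ and $\|B_\eps\|\leqslant K/\eps$.

For (i), the existence of $w$ was shown in Section \ref{sec:mass}. Let $(v,w)$ be subcritical on all clusters. By Lemma \ref{lem:closable} and the limit of \eqref{eq:H2}, $F_\alpha$ is semi-bounded and closable, and its closure has the same domain as that of $F$. Put
\[
A_\eps:=S_\alpha^\eps+\lambda,\qquad A_0:=H_\alpha+\lambda ,
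\]
and define $A_{D,\eps}$ on $\cH_D$ in the same way for each splitting $D$. By \eqref{eq:H2} we can fix $\lambda$ so that, for small $\eps$ and for all subsystems, these operators are at least $1$ and their forms are uniformly comparable with those at $\alpha=0$. We prove that $\|A_\eps^{-1}-A_0^{-1}\|\to0$ by induction on $|C|\geqslant2$.

\emph{Step 1: local convergence.} Let $\eps_n\to0$, $f_n\rightharpoonup f$, and $\psi_n:=A_{\eps_n}^{-1}f_n$. For radial cut-offs $\theta$ of arbitrarily large radius, \eqref{eq:IMS} bounds $Q_{\eps_n}(\theta\psi_n)$ uniformly. By Lemma \ref{lem:compact}, a subsequence converges in $L^2_{\rm loc}$ to some $\psi$, and $F(\theta\psi)$ is bounded independently of the radius. So $\psi$ lies in the form domain. Also $Q_{\eps_n}(\psi_n,\chi^{\eps_n})\to F(\psi,\chi)$ for every $\chi\in\cC$.

To treat the contact term, let $\theta=1$ near the support of $\chi$, and let $\zeta\in\cC$ be close to $\theta\psi$ in the form norm. By \eqref{eq:H2}, for every $\eta>0$,
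\[
\limsup_nB_{\eps_n}(\theta\psi_n-\zeta^{\eps_n})\leqslant K\big(\eta+\eta^{-1}\|\theta\psi-\zeta\|^2\big).
\]
By Lemma \ref{lem:recovery}, $B_{\eps_n}(\zeta^{\eps_n},\chi^{\eps_n})\to B(\zeta,\chi)$. Letting $\zeta\to\theta\psi$ and then $\eta\to0$ shows that $B_{\eps_n}(\psi_n,\chi^{\eps_n})\to B(\psi,\chi)$.

We can now pass to the limit in $A_{\eps_n}(\psi_n,\chi^{\eps_n})=\langle f_n,\chi^{\eps_n}\rangle$, and we find $\psi=A_0^{-1}f$. Thus $A_{\eps_n}^{-1}f_n\to A_0^{-1}f$ weakly and in $L^2_{\rm loc}$, whenever $f_n\rightharpoonup f$.

Let $\theta$ be bounded with compact support. Given $f_n\rightharpoonup0$, choose $\eps_n\to0$ so that $\|\theta(A_{\eps_n}^{-1}-A_0^{-1})f_n\|\to0$. Then $\theta A_0^{-1}f_n\to0$, so $\theta A_0^{-1}$ is compact. Together with the preceding paragraph this gives
\begin{equation}\label{eq:local}
\|\theta(A_\eps^{-1}-A_0^{-1})\|\to0 .
\end{equation}

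\emph{Step 2: decoupling.} Dilate the partition of Section \ref{sec:hardy} by a factor $L\geqslant1$, so that its gradients are $O(L^{-1})$. Write $\theta=\theta_D$, and let $\eps>0$. Expanding the inequality $A_{D,\eps}(e^{{\rm i}s\theta}\phi)\geqslant0$, which is quadratic in $s\in\R$, gives
\[
|\langle\phi,[-\Delta,\theta]\phi\rangle|\leqslant2A_{D,\eps}(\phi)^{1/2}\big\||\nabla\theta|\phi\big\|\leqslant KL^{-1}A_{D,\eps}(\phi).
\]
Since ${\rm i}[-\Delta,\theta]$ is symmetric, $\|A_{D,\eps}^{-1/2}[-\Delta,\theta]A_{D,\eps}^{-1/2}\|\leqslant K/L$.

Let $\psi=A_\eps^{-1}f$. All terms in the localisation formula for $A_\eps$ are non-negative, so $A_{D,\eps}(\theta\psi)\leqslant K\|f\|^2$. Moreover
\[
A_{D,\eps}\,\theta^2\psi=\theta^2f+2[-\Delta,\theta]\theta\psi+2|\nabla\theta|^2\psi .
\]
Therefore, as operators from $\cH$ to $\cH_D$,
\begin{equation}\label{eq:decouple}
\big\|\theta_D^2A_\eps^{-1}-A_{D,\eps}^{-1}\theta_D^2\big\|\leqslant K/L .
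\end{equation}

\emph{Step 3: conclusion.} By the induction hypothesis, the resolvents of the two parts converge in norm. So do their semigroups, the tensor products of these, and hence $A_{D,\eps}^{-1}$. When both parts are single particles there is nothing to prove. Taking weak limits shows that \eqref{eq:decouple} also holds for $\eps=0$. Summing over $D$ and using \eqref{eq:local} for $\theta_0^2$, we obtain $\limsup_{\eps\downarrow0}\|A_\eps^{-1}-A_0^{-1}\|\leqslant K/L$. Since $L$ is arbitrary, the proof is complete.
\end{proof}

\section{Uniqueness of the self-adjoint realisation}\label{sec:unique}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
For $\chi\in\cD$ and $u=\chi/G$, the function $\Delta u+2\nabla\log G\cdot\nabla u$ is bounded. So $\dot H\chi\in L^2$, and $F(\psi,\chi)=\langle\psi,\dot H\chi\rangle$ for $\psi\in\cC$. By Lemma \ref{lem:TMS}, $\cD$ is a form core. This identifies the Friedrichs extension.

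\emph{Sufficiency.} We use induction on $|C|$. Essential self-adjointness is classical for a pair \cite[Chapter I.1]{AGHH} and for particles of one species. Let $C$ be any other cluster, and let $(\dot H^*+1)\psi=0$. We must show that $\psi=0$.

Fix a configuration $x\ne0$, and let $C_1,\dots,C_k$, with $k\geqslant2$, be the groups of particles that coincide at $x$. Write $X=\bigoplus_iX_{C_i}\oplus Y$. Let $H_x$ be the sum of the unitary Hamiltonians of the groups and of $-\Delta_y$, $y\in Y$. By induction, the algebraic tensor product of the spaces $\cD_{C_i}$ and $C_c^\infty(Y)$ is an operator core of $H_x$.

Take a smooth cut-off $\theta=\theta_Y(y)\prod_i\theta_i(R_{C_i})$ that equals $1$ near $x$ and is supported where the groups are separated. Its normal derivatives vanish on the hyperplanes that meet its support. For $\chi$ in the core, the antisymmetrisation of $\theta\chi$ therefore belongs to $\cD$, and
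\[
\langle\theta\psi,(H_x+1)\chi\rangle=-\langle\psi,[-\Delta,\theta]\chi\rangle .
\]
The commutator contains only the derivatives $\nabla_y$ and $\partial_{R_{C_i}}$, the latter away from $R_{C_i}=0$. These are controlled by the form of $H_x$. For a cluster this follows from \eqref{eq:sep} and $\cL\geqslant0$, and for a pair from $F(\chi)=\int|r|^{-2}|\nabla(|r|\chi)|^2$.

The right side is thus bounded by $K\|(H_x+1)^{1/2}\chi\|$, so $\theta\psi$ belongs to the form domain of $H_x$. By a finite partition of unity, $\zeta\psi$ belongs to the domain of $F$ for every smooth symmetric $\zeta$ with compact support in $X\setminus\{0\}$.

Now let $\theta\in C_c^\infty(0,\infty)$ be a real function of $R$, and let $\zeta=1$ near its support. Approximate $\zeta\psi$ in the form norm by functions $\chi_k\in\cD$, and test the equation for $\psi$ against $\theta^2\chi_k\in\cD$. In the limit we obtain
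\[
F(\theta\psi)+\|\theta\psi\|^2=\|\theta'\psi\|^2 .
\]
Since $\ell_C\geqslant1$, it follows that
\[
\int\big(\theta^2R^{-2}-(\theta')^2+\theta^2\big)|\psi|^2\leqslant0 .
\]
By dominated convergence this extends to $\theta=\min\{(R-\eta)_+,1\}$, and then to $\theta=\min\{R,1\}$. For the last function $\theta^2R^{-2}\geqslant(\theta')^2$, and so $\psi=0$.

\emph{Necessity.} Suppose that $\ell_C=s^2$, with $0<s<1$, for some cluster $C$. Let $\Phi$ be a ground state of $\cL_C$, and let $\theta$ be a smooth cut-off equal to $1$ near $0$. The function
\[
\psi_C:=\theta(R_C)\,R_C^{1-s-\frac12\dim X_C}\,\Phi
\]
is square integrable because $s<1$. By \eqref{eq:sep} it solves the zero-energy equation where $\theta$ is constant, so it belongs to the domain of $\dot H_C^*$.

If $C\ne\cN$, multiply $\psi_C$ by a function in $C_c^\infty(X_C^\perp)$ that keeps the other particles far from $C$ and from each other, and antisymmetrise. In either case we obtain a function $\psi$ in the domain of $\dot H^*$ with $R_C^{-1}\psi\notin L^2$. By Proposition \ref{prop:hardy}(ii) and Lemma \ref{lem:recovery}, $F\geqslant\kappa R_C^{-2}$, so $\psi$ is not in the form domain. Hence $\dot H^*\ne H_{\alpha=0}$, and $\dot H$ is not essentially self-adjoint.
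\end{proof}

\end{document}
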